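# The conjectures of Greenberg and Howard, and non-vanishing of almost all modular central values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Howard's conjecture that the big Heegner point of a Hida family is not torsion. We prove Greenberg's conjecture on analytic ranks in Hida families in all even weights when the sign is $+1$, and in weight two when the sign is $-1$. These follow from new non-vanishing theorems. In fixed level, the number of newforms of weight $k$ with root number $+1$ and vanishing central value is bounded independently of $k$. In weight two and level $Np^n$, only $O(p^{n/2})$ newforms have analytic rank at least two.

## 1. Introduction

Let $f$ be a newform of even weight $k$ and trivial character. Write $r(f)$ for the order of $L(f,s)$ at $s=k/2$ and $\varepsilon(f)=(-1)^{r(f)}$ for its root number. Call $f$ *even* if $\varepsilon(f)=+1$.

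Let $p\ge5$. Let $\mathbf f$ be a primitive Hida family of tame level $N$ with coefficients in a domain $\mathbb I$, whose character is a power of the Teichmüller character. An arithmetic specialization $f_P$ has weight $k_P\ge2$ and nebentypus $\psi_P$ of $p$-power conductor. The characters $z^{k_P-2}\psi_P(z)$ interpolate to a character $\mathbb Z_p^\times\to\mathbb I^\times$. Fix a square root $\Theta$ of it.

For even $k_P$, put $\theta_P(z)=\Theta_P(z)z^{1-k_P/2}$, and let $f_P^\dagger$ be the newform attached to $f_P\otimes\theta_P^{-1}$. It has trivial character. Its root number equals a constant $w$ for all but finitely many $P$.

Greenberg [Gr2] conjectured that $r(f_P^\dagger)=(1-w)/2$ for all but finitely many $P$. Howard [Ho1, Conjecture 3.4.1] conjectured that his big Heegner point is not torsion.

**Theorem 1.**

1. *For all but finitely many $P$ of weight two, $r(f_P^\dagger)=(1-w)/2$.*
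2. *If $w=+1$, then $L(f_P^\dagger,k_P/2)\neq0$ for all but finitely many $P$ of even weight.*
3. *Assume, as in [Ho1], that the residual representation is absolutely irreducible. Let $F$ be an imaginary quadratic field of discriminant prime to $Np$ in which all primes dividing $N$ split. Then the big Heegner point $\mathfrak z_F\in H^1(F,\mathbf T^\dagger)$ is not $\mathbb I$-torsion.*

Part (3) removes the conjectural hypothesis from the structure theorem for big Shafarevich–Tate groups of Da Ronche, Longo, Vigni and Zerman [DLVZ, Theorem A].

In the remaining statements, newforms have trivial character.

**Theorem 2.** *For every $N$ there is a constant $C(N)$ such that, for every even $k$, at most $C(N)$ even newforms of level $N$ and weight $k$ satisfy $L(f,k/2)=0$.*

The number of even newforms grows linearly in $k$, so the proportion with non-zero central value tends to $100\%$.

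**Theorem 3.** *Let $p$ be any prime not dividing $N$. There is a constant $C=C(N,p)$ such that, for all $n$ and $k$:*

1. *at most $Ckp^{n/2}$ even newforms of weight $k$ and level $Np^n$ satisfy $L(f,k/2)=0$;*
2. *at most $Cp^{n/2}$ newforms of weight two and level $Np^n$ satisfy $r(f)\ge2$.*

**Corollary 4.** *As $n\to\infty$, the analytic rank and the Mordell–Weil rank of $J_0(Np^n)$ over $\mathbb Q$ are both asymptotic to $\frac12\dim J_0(Np^n)$.*

This is Brumer's conjecture [Br] for these levels.

### Previous results

For CM families, Greenberg's conjecture was treated by Greenberg [Gr1] and Rohrlich [Ro], whose theorem Jia [Ji] extended to all class numbers. For a general non-CM family, the known results propagate non-vanishing from one specialization where it is assumed [Ki, Ho2, Vi].

Iwaniec and Sarnak [IS] proved non-vanishing for half of the even forms, in large squarefree level or on average over the weight. Under GRH the proportion is $9/16$ [ILS]. Positive proportions are known in a single large weight [Lu, BF1] and in prime power level [BF2].

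### What is not proved

We do not treat complex derivatives in weight $k>2$. That case of Greenberg's conjecture involves the non-degeneracy of heights of Heegner cycles; see [Vi]. Our constants are ineffective, and we give no lower bound for the non-zero values.

### Method

The proof has four steps.

1. On each large component of the $p$-adic Hecke algebra of $\mathrm{PGL}_2$, the central values of even forms are generically all zero or generically all non-zero (§5).
2. Every such component contains many forms of level prime to $p$. By changing $p$, we remove the primes from the level one at a time. At level one and $p=2$, a single component contains almost all forms (§6).
3. Heegner points carry the result over to derivatives in weight two (§7).
4. The exceptional forms are permuted by Galois conjugation. The bound $p^{n/2}$ then forces a counterexample to Theorem 1(1) to have small Hecke fields, and so, by a theorem of Hida, to have CM (§8).

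Step 1 is inspired by the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota [BKNO], and by the use of the symbol $\{0,\infty\}$ in [Em1, CW]. Step 2 recalls the "killing ramification" of Khare and Wintenberger.

## 2. Multiplicities in Iwasawa modules

Until §8, $p$ is any prime. Fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. Let $E/\mathbb Q_p$ be finite, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$.

Put $G=\mathrm{PGL}_2(\mathbb Q_p)$ and $K=\mathrm{PGL}_2(\mathbb Z_p)$. Let $K_m$ be the principal congruence subgroup of level $p^m$, and put $\Lambda=\mathcal O[[K]]$ and $\Lambda_m=\mathcal O[[K_m]]$. Write $n(x)$ and $\bar n(x)$ for the upper and lower unipotent matrices.

For $m\ge3$ the group $K_m$ is uniform, with generators $n(p^m)$, $\bar n(p^m)$ and $\mathrm{diag}(1+p^m,1)$. So $\Lambda_m$ is a noetherian domain and
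$$\operatorname{gr}(\Lambda_m/\varpi)=\mathbb F[x,y,z],\tag{2.1}$$
where the variables are the symbols of $g-1$ for the three generators.

All $\Lambda$-modules below are finitely generated. Put $\operatorname{rk}X=\operatorname{rank}_{\Lambda_m}(X)/[K:K_m]$. Call $X$ *torsion* if $\operatorname{rk}X=0$. For a finite-dimensional continuous representation $V$ of $K$, put $d(X,V)=\dim\operatorname{Hom}_K(X,V)$. For even $k\ge2$, let $W_k=\operatorname{Sym}^{k-2}\otimes\det^{1-k/2}$.

**Lemma 2.1.** *Let $T$ be torsion.*

(a) *For fixed $n$, $\dim\operatorname{Hom}_{K_n}(T,W_k)$ is bounded independently of $k$.*

(b) *Uniformly in $k$ and $n$, $\dim\operatorname{Hom}_{K_n}(T,W_k)=O(kp^{2n})$.*

Part (a) is due to Fu [Fu] for odd $p$, and (b) goes back to Harris [Ha]. We give proofs valid for all $p$.

*Proof.* (a) Take $m\ge\max(n,3)$. It suffices to bound the kernel on $W_k$ of a non-zero $\lambda\in\Lambda_m$. Write $k=2s+2$, and realize $W_k$ on polynomials of degree at most $2s$:
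$$(gP)(z)=j^s\,P(z+\xi),\qquad j=\frac{(bz+d)^2}{\det g},\quad \xi=\frac{az+c}{bz+d}-z .$$
For $g\in K_m$, both $j-1$ and $\xi$ lie in $p^3\mathbb Z_p\langle z\rangle$. Put $\partial=p\,\frac{d}{dz}$. By Taylor's formula, $\lambda$ acts as
$$\lambda_s=\sum_{i\ge0}a_i(s,z)\,\partial^i,\qquad a_i\in p^i\mathcal O\langle s,z\rangle .$$
The $a_i$ are not all zero, because the matrix coefficients of the $W_k$ span a dense subspace of $C(K_m,E)$.

The $z$-coefficients of all the $a_i$ generate a non-zero ideal of $E\langle s\rangle$. Finitely many of them generate it, say with $i\le i_0$. The open mapping theorem gives a constant $c$ such that, in Gauss norms,
$$|a_i(s,\cdot)|\le c\,|p|^i\max_{l\le i_0}|a_l(s,\cdot)|\qquad(s\in\mathbb Z_p).$$
The maximum vanishes for only finitely many $s$, which we discard. For the other $s$, let $e$ be the last index at which $|a_i(s,\cdot)|$ is largest. Then $e$ is bounded independently of $s$.

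Let $\Omega$ be the completion of $E(z)$ for the Gauss norm. Let $\Omega\langle\partial\rangle$ be the ring of operators $\sum c_i\partial^i$ with $c_i\to0$. Its reduction is the commutative ring $\mathbb F(z)[\partial]$. Euclidean division and successive approximation give
$$\partial^e\equiv\sum_{i<e}c_i\partial^i \pmod{\Omega\langle\partial\rangle\lambda_s}.$$
So every polynomial killed by $\lambda_s$ solves one linear differential equation of order $e$. By the Wronskian criterion, the kernel has dimension at most $e$.

(b) We may assume $n\ge3$ and replace $T$ by $\Lambda_3/\Lambda_3\lambda$ with $\lambda\notin\varpi\Lambda_3$. Put $q=p^{n-3}$. By (2.1), the dimension of $(T/\varpi)_{K_n}$ is at most that of $\mathbb F[x,y,z]/(x^q,y^q,z^q,\operatorname{gr}\lambda)$, which is $O(q^2)$. So $T$ has $O(p^{2n})$ generators over $\Lambda_n$. ∎

**Lemma 2.2.** *For every $\Lambda$-module $X$ there is a torsion module $T$ such that, for all $V$,*
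$$d(X,V)\ge\operatorname{rk}(X)\dim V-d(T,V).$$

*Proof.* The group $K$ has no non-trivial finite normal subgroup. So $\Lambda/\varpi$ is a prime ring [AB], and hence so is $\Lambda$. By Goldie's theorem, its ring of fractions $Q=\operatorname{Frac}(\Lambda_3)\otimes_{\Lambda_3}\Lambda$ is simple artinian.

Therefore $(Q\otimes_\Lambda X)^a\cong Q^b$ with $b/a=\operatorname{rk}X$. Clearing denominators gives a map $X^a\to\Lambda^b$ with torsion cokernel $T$. Applying $\operatorname{Hom}_K(-,V)$ gives $a\,d(X,V)\ge b\dim V-d(T,V)$. ∎

## 3. Completed modular symbols

Fix $N$ prime to $p$. Let $\mathcal S$ be the set of newforms with trivial character, any even weight, and level $Np^n$ for some $n\ge0$. For $f\in\mathcal S$, let $k(f)$ be its weight and $\pi_f$ its local component at $p$.

### 3.1. The representation $\Pi$

Let $\Delta_0$ be the group of degree zero divisors on $\mathbb P^1(\mathbb Q)$. Let $U\subset\mathrm{PGL}_2(\mathbb A_f^p)$ be the level subgroup of type $\Gamma_0(N)$, and put $\Gamma=\mathrm{PGL}_2(\mathbb Q)\cap UK$. Note that $\Gamma$ contains $\mathrm{diag}(-1,1)$. Consider
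$$\widetilde\Pi=\operatorname{Hom}_{\mathrm{PGL}_2(\mathbb Q)}\big(\Delta_0,\;C(\mathrm{PGL}_2(\mathbb A_f)/U,\mathcal O)\big)[1/p]=\operatorname{Hom}_\Gamma(\Delta_0,C(K,E)).$$

Since $\Delta_0$ is finitely generated over $\Gamma$, this is an admissible unitary Banach representation of $G$. It carries Hecke operators $T_\ell$ for $\ell\nmid Np$ and Atkin–Lehner involutions $w_\ell$ for $\ell\mid N$. Put $w_N=\prod_{\ell\mid N}w_\ell$.

Let $\Pi\subset\widetilde\Pi$ be the new part, that is, the common kernel of the two trace maps to level $N/\ell$ for all primes $\ell\mid N$. Let $M$ be the $\mathcal O$-dual of its unit ball. It is a finitely generated $\Lambda$-module with a compatible action of $G$. We regard vectors of $\Pi\otimes\overline{\mathbb Q}_p$ as continuous functionals on $M$.

Let $V=W_k\otimes\sigma$ with $\sigma$ a smooth representation of $K$. Then $\operatorname{Hom}_K(M,V)$ is the new part of the classical space of modular symbols $\operatorname{Hom}_\Gamma(\Delta_0,V)$. Eichler–Shimura theory therefore describes the locally algebraic vectors (compare [Em1]):
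$$\Pi^{\rm alg}\otimes\overline{\mathbb Q}_p=\mathrm{Eis}\oplus\bigoplus_{f\in\mathcal S}\pi_f\otimes W_{k(f)}.\tag{3.1}$$
Each $f$ occurs once, because $\Gamma$ contains an element of determinant $-1$. The $T_\ell$ separate the summands.

The Eisenstein part of $\operatorname{Hom}_K(M,V)$ consists of boundary symbols. So its dimension is at most $d(B,V)$, where $B=\bigoplus_c\Lambda/\Lambda(u_c-1)$. Here $c$ runs over the cusps of $\Gamma$, and $u_c\in\Gamma$ is a non-trivial unipotent element fixing $c$. The module $B$ is torsion.

### 3.2. The period

Put $t=\mathrm{diag}(p,1)$ and $A=\mathrm{diag}(\mathbb Z_p^\times,1)$. Write $A=\mu\times\gamma^{\mathbb Z_p}$, where $\mu$ is finite and $\gamma$ generates $1+2p\mathbb Z_p$.

Define $\delta\in M$ by $\delta(\phi)=\phi\big((0)-(\infty)\big)(1)$. Let $\iota$ be minus the right translation by $\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$, placed at the primes dividing $Np$. This involution commutes with the $T_\ell$ and $w_\ell$, and it conjugates $t$ and the elements of $A$ to their inverses.

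The rational matrix $t$ fixes $(0)-(\infty)$, and $\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$ negates it. Hence
$$t\delta=\delta,\qquad\iota\delta=\delta.\tag{3.2}$$

For $f\in\mathcal S$ of weight $k$ and level $Np^n$, let $\phi_f\in\pi_f\otimes W_k$ be the newvector tensored with $(XY)^{k/2-1}$. It has three classical properties.

**(P1)** *$\phi_f(\delta)\ne0$ if and only if $L(f,k/2)\ne0$.* Indeed, $\phi_f(\delta)$ is a non-zero multiple of $\int_0^{i\infty}f(z)z^{k/2-1}dz$. Symmetrizing under $\mathrm{diag}(-1,1)$ does not change this period, since that matrix fixes both the divisor and $(XY)^{k/2-1}\in W_k$.

**(P2)** *The vectors $t^j\phi_f$, $j\in\mathbb Z$, form a basis of $(\pi_f\otimes W_k)^A$.* Every $A$-fixed vector of $\pi_f$ has a $t$-translate fixed by a subgroup of type $\Gamma_0(p^m)$, so this is oldform theory [Ca].

**(P3)** *$\iota\phi_f=\varepsilon(f)\,t^n\phi_f$.* The matrix acts on $(XY)^{k/2-1}$ by $(-1)^{k/2-1}$, and $\varepsilon(f)$ is $(-1)^{k/2}$ times the Fricke eigenvalue.

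### 3.3. Input from the $p$-adic local Langlands correspondence

For a module $X$ with a $G$-action, let $\mathcal K(X)$ be the Koszul complex $X\to X^2\to X$ of $(\gamma-1,\,t-1)$, in homological degrees $2,1,0$.

An absolutely irreducible admissible unitary Banach representation is *non-ordinary* if it is not a subquotient of a unitary principal series. We use the following three results, enlarging $E$ when necessary. They hold for every $p$.

**(L1) Finiteness over the centre.** *There is a complete semilocal noetherian $\mathcal O$-algebra $Z$, with finite residue fields, acting functorially on the $G$-stable subquotients of powers of $M$. There is an exact faithful $Z$-linear functor $X\mapsto\mathsf m(X)$ from these to finitely generated $Z$-modules.*

Indeed, admissible smooth representations of $G$ are locally finite [Em2], and $M$ meets only finitely many blocks. Take $Z$ to be their centre, and $\mathsf m=\operatorname{Hom}(P,-)$ for a projective generator $P$. The finiteness is [PT, Theorem 1.1], which completes [Pa].

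**(L2) Fibres.** *Let $\Pi'$ be an admissible unitary Banach representation of finite length in these blocks, on which $Z$ acts by scalars. If $\Pi'$ has a non-ordinary subquotient $\Pi_0$, then it is a direct sum of copies of $\Pi_0$ and a finite-dimensional representation.*

By [PT, Theorem 1.2] and [CDP, Theorem 1.1], $\Pi_0$ is the only infinite-dimensional constituent. By [PT, §1], it has no extensions with other irreducibles, and its iterated self-extensions correspond to modules over a Galois deformation ring. That ring is topologically generated by traces, which act here by scalars.

**(L3) Torus homology.** *If $X$ is dual to an irreducible smooth representation over $\mathbb F$, then $\mathcal K(X)$ has finite homology. If $X$ is dual to a non-ordinary Banach representation, then $\dim H_1(\mathcal K(X))^\mu=2$.*

Colmez's theory ([Co], [CD, §III], [CDP]) gives an étale $(\varphi,\Gamma)$-module $D$ and a torus-equivariant map $X\to\varprojlim_\psi D^\sharp$, with $t^{-1}$ acting as $\psi$. In the first case its kernel and cokernel are finite. In the second case it is an isomorphism onto the bounded sequences, and $D$ is irreducible of rank two.

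The projection to $D$ induces isomorphisms on the kernel and cokernel of $\psi-1$. So, up to the finite error, $\mathcal K(X)$ is Herr's complex computing Galois cohomology over $\mathbb Q_p(\mu_{2p})$. Tate's finiteness theorem and Euler characteristic formula give (L3).

### 3.4. The Hecke algebra

Let $R\subset\operatorname{End}_G(M)$ be the $Z$-algebra generated by the $T_\ell$ and $w_\ell$. It is commutative. By (L1) it is finite over $Z$, hence noetherian, semilocal and compact.

By (3.1) and Schur's lemma, $R$ acts on $\pi_f\otimes W_{k(f)}$ through a character $x_f:R\to\overline{\mathbb Q}_p$. Its image is finite over $\mathcal O$, because $R$ preserves a lattice in each $\operatorname{Hom}_{K_n}(M,W_k)$.

## 4. Thin sets and large primes

Call $\Sigma\subset\mathcal S$ *thin* if there is a torsion module $T$ such that, for all $k$ and all $n\ge1$,
$$\sum_{f\in\Sigma,\ k(f)=k}\dim\pi_f^{K_n}\le\dim\operatorname{Hom}_{K_n}(T,W_k).$$

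**Lemma 4.1.** *In a thin set, the number of forms of weight $k$ and level $Np^n$ is $O(kp^{n/2})$. For fixed $n$ it is bounded independently of $k$.*

*Proof.* Suppose $\pi_f$ has conductor dividing $p^{2m}$, with $m\ge1$. Then so does $\pi_f\otimes\chi$ for every character $\chi$ of conductor dividing $p^m$. Translating the newvector of this twist by $t^m$ gives a non-zero vector of $\pi_f^{K_m}$ on which $A$ acts by $\chi^{-1}$. Hence $\dim\pi_f^{K_m}\ge(p-1)p^{m-1}$.

Now take $m=\max(1,\lceil n/2\rceil)$ and apply Lemma 2.1. ∎

Decompose $Q\otimes_\Lambda M$ as a finite direct sum of indecomposable $(Q,R)$-bimodules $V_i$. By Fitting's lemma, each element of $R$ acts on $V_i$ either nilpotently or bijectively. Those acting nilpotently form a prime ideal $\mathfrak q_i$, which does not contain $p$. We call these finitely many primes *large*.

For a large prime $\mathfrak q$ and $h\in R\smallsetminus\mathfrak q$, put
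$$\mathcal S(\mathfrak q,h)=\{f\in\mathcal S: x_f(\mathfrak q)=0,\ x_f(h)\neq0\}.$$
Let $s_{\mathfrak q}=\pm1$ be the image of $w_N$ in $R/\mathfrak q$.

**Lemma 4.2.** *Choose $h_{\mathfrak q}\notin\mathfrak q$ for each large prime $\mathfrak q$. Then the complement $\Sigma$ of $\bigcup_{\mathfrak q}\mathcal S(\mathfrak q,h_{\mathfrak q})$ is thin.*

*Proof.* Filter each $V_i$ by the powers of $\mathfrak q_i$, and pull back to $M$. This gives a finite filtration of $M$ by bimodules. Its first piece $M_0$ is torsion. Each other graded piece $M_j$ is killed by a large prime $\mathfrak q$, and $h_j=h_{\mathfrak q}$ is injective on it. So
$$T=M_0\oplus\bigoplus_{j>0}M_j/h_jM_j$$
is torsion.

The sum of the $x_f$-eigenspaces in $\operatorname{Hom}_{K_n}(M,W_k)$, over $f\in\Sigma$, is a semisimple $R$-module. It inherits a filtration whose graded pieces embed in the spaces $\operatorname{Hom}_{K_n}(M_j,W_k)$.

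For $j>0$, any $x_f$ occurring in the $j$-th piece kills the corresponding $\mathfrak q$. Since $f\in\Sigma$, it also kills $h_j$. So this piece lies in $\operatorname{Hom}_{K_n}(M_j/h_jM_j,W_k)$. Adding dimensions proves the lemma. ∎

**Lemma 4.3.** *Let $\mathfrak q$ be large and $h\notin\mathfrak q$. There is a number $\rho>0$, equal to the rank of some $\Lambda$-module, such that $\mathcal S(\mathfrak q,h)$ contains:*

(a) *at least $\rho k-O(1)$ forms of level $N$ and weight $k$, all with root number $(-1)^{k/2}s_{\mathfrak q}$;*

(b) *a form $f$ of weight greater than $2$ with $\pi_f$ supercuspidal;*

(c) *an even form of weight two and level divisible by $p^2$.*

*Proof.* Say $\mathfrak q=\mathfrak q_i$. Let $X$ be the image of $M$ in $V_i/\mathfrak qV_i$, and put $\rho=\operatorname{rk}X>0$. The module $X/hX$ is torsion.

Let $V=W_k\otimes\sigma^\vee$ with $\sigma$ smooth. The subspace $\operatorname{Hom}_K(X,V)$ of $\operatorname{Hom}_K(M,V)$ is killed by $\mathfrak q$. Its Eisenstein part has dimension at most $d(B,V)$. Its cuspidal eigenspaces with $x_f(h)=0$ have total dimension at most $d(X/hX,V)$. By Lemma 2.2, there is a torsion module $T$, independent of $k$ and $\sigma$, such that
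$$\sum_{\substack{f\in\mathcal S(\mathfrak q,h)\\ k(f)=k}}\dim\operatorname{Hom}_K(\sigma,\pi_f)\ \ge\ \rho(k-1)\dim\sigma-d(T,W_k\otimes\sigma^\vee).\tag{4.1}$$

For fixed $\sigma$, the last term is bounded by Lemma 2.1(a). Taking $\sigma$ trivial gives (a). Taking $\sigma$ to be a cuspidal representation of $\mathrm{PGL}_2(\mathbb F_p)$, and $k$ large, gives (b).

For (c), let $n$ be large and let $\chi$ be a primitive character modulo $p^n$ with $\chi(-1)=-s_{\mathfrak q}$. Let $p^m$ be the conductor of $\chi^2$, so $m\ge n-1$. Induce the character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\chi\big((ad-bc)/d^2\big)$ from the subgroup $p^m\mid c$ to $K$, and call the result $\sigma_\chi$. By [Ca]:

- $\sigma_\chi$ is irreducible, trivial on $K_n$, and of dimension at least $p^{n-1}$;
- it determines $\chi$ up to inversion;
- any $\pi_f$ containing it is a principal series whose characters restrict to $\chi^{\pm1}$ on $\mathbb Z_p^\times$.

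Such a $\pi_f$ has conductor $p^{2n}$ and local root number $\chi(-1)$. In weight two, $f$ is therefore even.

There are $\gg p^n$ distinct $\sigma_\chi$. By Lemma 2.1(b),
$$\sum_{\sigma_\chi}\dim\sigma_\chi\cdot d(T,\sigma_\chi^\vee)\le\dim\operatorname{Hom}_{K_n}(T,W_2)=O(p^{2n}).$$
So some $\chi$ has $d(T,\sigma_\chi^\vee)=O(1)$. For this $\chi$ and $k=2$, the right side of (4.1) is positive once $n$ is large. ∎

## 5. A zero–one law

**Lemma 5.1.** *Let $u$ be a $\gamma$-fixed vector in a unitary Banach representation of $G$. If $(t-1)u$ is locally algebraic, then so is $u$.*

*Proof.* Put $v=(t-1)u$. Choose $m\ge3$ and $e$ such that $(n(x)-1)^e$ and $(\bar n(x)-1)^e$ kill $v$ for all $x\in p^m\mathbb Z_p$.

Since $n(x)t^{-j}=t^{-j}n(p^jx)$, the operator $(n(p^m)-1)^e$ kills $u-t^{-j}u=\sum_{i=1}^jt^{-i}v$. Therefore
$$(n(p^m)-1)^eu=t^{-j}\,(n(p^{m+j})-1)^eu .$$
By continuity and unitarity, the right side tends to $0$ as $j\to\infty$. So $(n(p^m)-1)^eu=0$. Using $t^j$ instead gives $(\bar n(p^m)-1)^eu=0$.

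Thus $u$ is killed by a left ideal $J\subset\Lambda_m$ whose symbols modulo $\varpi$ include $x^e$, $y^e$ and $z$. By (2.1) and Nakayama's lemma, $\Lambda_m/J$ is finite over $\mathcal O$. So $u$ generates a finite-dimensional representation of $K_m$. As $u$ has weight zero, the associated Lie algebra representation is a sum of copies of various $W_k$ with $k$ even. Hence $u$ is locally algebraic. ∎

**Lemma 5.2.** *For every $G$-stable subquotient $X$ of $M$, the homology of $\mathcal K(X)$ is finitely generated over $Z$.*

*Proof.* By dévissage we may assume that $X$ is a torsion-free $Z/\mathfrak p$-module for a prime $\mathfrak p$. We use induction on $\dim Z/\mathfrak p$.

If $\mathfrak p$ is maximal, then $X$ has finite length by (L1), and (L3) applies. Otherwise choose a non-zero non-unit $a\in Z/\mathfrak p$. Then $H_i(\mathcal K(X))/a$ embeds in $H_i(\mathcal K(X/aX))$, which is finitely generated by induction. The topological Nakayama lemma now applies to the compact module $H_i(\mathcal K(X))$. ∎

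**Proposition 5.3.** *For each large prime $\mathfrak q$ there is $h\notin\mathfrak q$ such that the central value vanishes either for every even $f\in\mathcal S(\mathfrak q,h)$ or for none.*

*Proof.* Put $R'=(R/\mathfrak q)[1/p]$, $X=M/\mathfrak qM$ and $Y=X/(\gamma-1)X$. Define
$$\mathcal N=\big(\ker(t-1\mid Y)[1/p]\big)^\mu .$$
This is a quotient of $H_1(\mathcal K(X))[1/p]^\mu$, so it is a finitely generated $R'$-module by Lemma 5.2. The involution $\iota$ splits it as $\mathcal N^+\oplus\mathcal N^-$. By (3.2), the $\mu$-average of $\delta$ defines an element $\bar\delta\in\mathcal N^+$.

If $x_f(\mathfrak q)=0$, then $\phi_f$ induces an $x_f$-linear functional on $\mathcal N$. By (P3), it vanishes on $\mathcal N^{-\varepsilon(f)}$.

*Step 1: $\phi_f$ is non-zero on $\mathcal N^{\varepsilon(f)}$.*

Suppose not. Then $\phi_f$ kills $\ker(t-1\mid Y)$. So $\phi_f=u\circ(t-1)$ for a continuous functional $u$ on $(t-1)Y$.

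By Lemma 5.2, the $p$-power torsion of $Y/(t-1)Y$ has bounded exponent. So $u$ extends to the preimage $Y_1\subset Y$ of this torsion. The compact $\mathcal O$-module $Y/Y_1$ is torsion-free, hence projective. So $u$ extends to $Y$.

Now $u$ is a $\gamma$-fixed vector of $\Pi$, over a finite extension of $E$, and $(t^{-1}-1)u=\phi_f$. By Lemma 5.1, $u$ is locally algebraic. Project it to the $f$-summand of (3.1) and average over $\mu$. We find $\phi_f\in(t^{-1}-1)(\pi_f\otimes W_{k(f)})^A$, which contradicts (P2).

*Step 2: both $\mathcal N^+$ and $\mathcal N^-$ have positive rank.*

If one of them had rank zero, some $h\notin\mathfrak q$ would kill it. By Lemma 4.3(a), $\mathcal S(\mathfrak q,h)$ contains forms of both signs. This contradicts Step 1.

*Step 3: $\mathcal N$ has rank at most two.*

Choose $h\notin\mathfrak q$ such that $\mathsf m(X)[1/h]$ is free over $(R/\mathfrak q)[1/h]$. Choose $f\in\mathcal S(\mathfrak q,h)$ of weight $k>2$ with $\pi_f$ supercuspidal, by Lemma 4.3(b). Let $\kappa$ be the residue field of $R'$ at $x_f$.

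As $\mathsf m$ is exact and faithful, it commutes with tensoring by a resolution of $R/\ker x_f$ by finite free $R/\mathfrak q$-modules, and it detects whether a power of $p$ kills the homology. Hence
$$\operatorname{Tor}_i^{R'}(X[1/p],\kappa)=0\qquad(i>0).$$
The complex $\mathcal K(X)[1/p]^\mu$ has finitely generated homology, so it has a resolution by finite free $R'$-modules. Upper semicontinuity and the vanishing of Tor give
$$\operatorname{rank}\mathcal N\le\dim_\kappa H_1\big(\mathcal K(X\otimes_R\kappa)\big)^\mu .\tag{5.1}$$

The module $X\otimes_R\kappa$ is dual to the $x_f$-eigenspace $\Pi_f$ of $\Pi$, which has finite length by (L1). Extend scalars so that its constituents are absolutely irreducible. By (3.1), $\Pi_f^{\rm alg}=\pi_f\otimes W_k$. This irreducible representation embeds in some constituent $\Pi_0$.

We claim that $\Pi_0$ is non-ordinary. First, $\pi_f\otimes W_k$ has no non-zero functional invariant under the upper unipotent subgroup, so it does not embed in a principal series. Second, the locally algebraic vectors in $C(\mathbb P^1(\mathbb Q_p),E)/E$ are smooth: they lift to $K$-finite functions on $\mathbb P^1(\mathbb Q_p)$, and these are locally constant. Since $k>2$, $\Pi_0$ is neither a twist of this Steinberg representation nor a character. This proves the claim.

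Now apply (L2). Since $\Pi_f^{\rm alg}$ is irreducible, there is only one copy of $\Pi_0$ and no finite-dimensional summand. So $\Pi_f=\Pi_0$. By (L3), the right side of (5.1) equals $2$.

*Step 4: conclusion.*

Steps 2 and 3 show that $\mathcal N^+$ has rank one. Choose $h\notin\mathfrak q$ such that $\mathcal N^+[1/h]$ is free on a generator $\nu$, and write $\bar\delta=a\nu$ with $a\in R'[1/h]$. Replacing $h$ by a multiple, we may assume that $a$ is zero or a unit.

For even $f\in\mathcal S(\mathfrak q,h)$ we have $\phi_f(\delta)=x_f(a)\,\phi_f(\nu)$, and $\phi_f(\nu)\ne0$ by Step 1. The result follows from (P1). ∎

Call $\mathfrak q$ *bad* if the first alternative of Proposition 5.3 holds.

## 6. Changing the prime

**Theorem 6.1.** *For every pair $(p,N)$ with $p\nmid N$, no large prime is bad. Moreover, Theorem 2 and Theorem 3(1) hold.*

*Proof.* Let $\mathsf A(N)$ be the assertion of Theorem 2 at level $N$. Let $\mathsf B(p,N)$ be the assertion that no large prime for $(p,N)$ is bad.

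*$\mathsf B(p,N)$ implies $\mathsf A(Np^n)$ for all $n\ge0$, and Theorem 3(1) for $(p,N)$.* By Proposition 5.3 and Lemma 4.2, the even forms in $\mathcal S$ with vanishing central value form a thin set. Apply Lemma 4.1.

*$\mathsf A(N)$ implies $\mathsf B(p,N)$ for every $p\nmid N$.* Suppose $\mathfrak q$ is bad. In each weight with $(-1)^{k/2}=s_{\mathfrak q}$, Lemma 4.3(a) gives $\rho k-O(1)$ even forms of level $N$ with vanishing central value. This contradicts $\mathsf A(N)$.

*$\mathsf B(2,1)$ holds.* Let $H\subset\mathrm{PGL}_2(\mathbb Z_2)$ be the image of the group of matrices with
$$a\equiv d\equiv1\pmod4,\qquad b\equiv c\equiv0\pmod2 .$$
It is a pro-$2$ group of index $12$. It is torsion-free, since an involution in $\mathrm{PGL}_2$ has trace zero, while here $a+d\equiv2\pmod 4$. So $\mathcal O[[H]]$ is a domain [AB], and the rank of every $\Lambda$-module lies in $\frac1{12}\mathbb Z$.

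Thus $\rho\ge1/12$ in Lemma 4.3. There are only $k/12+O(1)$ newforms of level one and weight $k$. So each set $\mathcal S(\mathfrak q,h)$ contains all but $O(1)$ of them.

If $\mathfrak q$ were bad, the number of level one forms of weight $k$ with non-zero central value would be bounded. But this number is unbounded [IS, Lu].

We conclude that $\mathsf A(1)$ holds, and that $\mathsf A(N)$ implies $\mathsf A(Np^n)$ whenever $p\nmid N$. Induction on the number of prime factors gives $\mathsf A(N)$ for all $N$, and hence $\mathsf B(p,N)$ for all pairs. ∎

## 7. Derivatives in weight two

Let $\mathcal S_2\subset\mathcal S$ be the set of forms of weight two and level divisible by $p^2$. For $g\in\mathcal S_2$ we have $a_m(g)=0$ whenever $p\mid m$.

The next construction is a version, over $R$, of the $p$-adic Waldspurger formula of [BDP, LZZ].

**Proposition 7.1.** *Let $F$ be an imaginary quadratic field in which all primes dividing $2Np$ split. There is $\mathcal L_F\in R$ such that, for every $g\in\mathcal S_2$,*
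$$x_g(\mathcal L_F)\neq0\iff\operatorname{ord}_{s=1}L(g/F,s)=1 .$$

*Proof.* Let $\mathcal X$ be the ordinary locus of $Y_0(N)$, a smooth affine formal scheme over $\mathbb Z_p$. Let $\mathcal V$ be its ring of functions, tensored with $\mathcal O$. By the $q$-expansion principle, an element of $\mathcal V\otimes_{\mathcal O}\overline{\mathbb Q}_p$ whose $q$-expansion has coefficients in $\mathcal O$ lies in $\mathcal V$.

For $g\in\mathcal S_2$, the series
$$\Phi_g=\sum_{p\nmid m}\frac{a_m(g)}m\,q^m=\lim_{i\to\infty}\Big(q\frac d{dq}\Big)^{(p-1)p^i-1}g$$
is a $p$-adic modular form of weight zero. So it lies in $\mathcal V\otimes_{\mathcal O}\overline{\mathbb Q}_p$.

Choose an ideal $\mathfrak n\subset\mathcal O_F$ with quotient $\mathbb Z/N$. Let $\mathcal D$ be the sum of the Heegner points $(\mathcal E,\mathcal E[\mathfrak n])$ over the class group of $F$. This divisor is rational over $F\subset\mathbb Q_p$ and lies in $\mathcal X$. So evaluation at $\mathcal D$ is a linear map $\mathcal V\to\mathcal O$.

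*Interpolation.* For $p\nmid m$ there is $\tau_m\in R$ with $x_g(\tau_m)=a_m(g)$ for all $g\in\mathcal S_2$. Here we use that $a_\ell(g)=-x_g(w_\ell)$ if $\ell\,\|\,N$, and $a_\ell(g)=0$ if $\ell^2\mid N$.

Let $\Sigma\subset\mathcal S_2$ be finite and stable under $\operatorname{Gal}(\overline{\mathbb Q}_p/E)$. Let $R_\Sigma$ be the image of $R$ under $(x_g)_{g\in\Sigma}$; it is finite and free over $\mathcal O$.

Every linear map $R_\Sigma\to\mathcal O$ is a $\overline{\mathbb Q}_p$-combination of the $x_g$. By the $q$-expansion principle, it sends $\sum_{p\nmid m}m^{-1}\tau_mq^m$ into $\mathcal V$. So this series lies in $\mathcal V\otimes_{\mathcal O}R_\Sigma$, and we can evaluate it at $\mathcal D$. The values are compatible as $\Sigma$ grows. By compactness of $R$, there is $\mathcal L_F\in R$ with
$$x_g(\mathcal L_F)=\Phi_g(\mathcal D)\qquad(g\in\mathcal S_2).$$

*Comparison with the logarithm.* Let $g$ have level $Np^n$, and let $\omega_g$ be its differential. The canonical subgroup of order $p^n$ embeds $\mathcal X$ in the formal completion of the smooth locus of the Katz–Mazur model of $X_0(Np^n)$. Put $\Psi(x)=\log_{\omega_g}\big((x)-(\infty)\big)$, using the logarithm of $J_0(Np^n)$.

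By the Néron mapping property, each residue disc of $\mathcal X$ maps into a coset of the formal group. So $\Psi$ is analytic on each disc. Since $d\Psi=\omega_g=d\Phi_g$, the function $\Psi-\Phi_g$ is constant on each disc.

The correspondence $U_p$ kills $\Phi_g$. It also kills $\Psi$, because $a_p(g)=0$ and $U_p(\infty)=p(\infty)$. The $p$ points of $U_p(x)$ lie in a single residue disc, and every disc arises in this way. So all the constants are zero, and $\Psi=\Phi_g$.

The canonical subgroup of $\mathcal E$ is $\mathcal E[\mathfrak p^n]$, where $\mathfrak p$ is the prime given by $F\subset\mathbb Q_p$. So $\mathcal D$ maps to the Heegner divisor of level $Np^n$. Hence
$$x_g(\mathcal L_F)=\log_{\omega_g}(y),$$
where $y\in A_g(F)$ is the Heegner point on the abelian variety attached to $g$.

*Non-vanishing of the logarithm.* By Gross–Zagier [GZ], $y$ is non-torsion exactly when $L(g/F,s)$ has a simple zero. It remains to show that $\log_{\omega_g}(y)\ne0$ when $y$ is non-torsion. This is proved in [BSW], and we recall an argument.

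Suppose the logarithm vanishes. The $p$-adic analytic subgroup theorem [Ma, FP] gives a non-zero abelian subvariety of $A_{g,\overline{\mathbb Q}}$ whose Lie algebra is killed by $\omega_g$. The sum of its Hecke translates has the same property, so it is a proper subvariety.

The Hecke field acts on this sum. That field is totally real of degree $\dim A_g$. But the degree of a totally real field acting on a non-zero abelian variety in characteristic zero divides the dimension. This is a contradiction. ∎

*Proof of Theorem 3(2).* Let $\mathfrak q$ be large. By Theorem 6.1 and Lemma 4.3(c), there is $g\in\mathcal S_2$ with $x_g(\mathfrak q)=0$ and $L(g,1)\ne0$.

By [BFH], there is an imaginary quadratic field $F$, in which all primes dividing $2Np$ split, such that $L(g\otimes\chi_F,s)$ has a simple zero at $s=1$. Then $x_g(\mathcal L_F)\neq0$. So $h_{\mathfrak q}=\mathcal L_F$ does not lie in $\mathfrak q$.

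If $f\in\mathcal S_2$ has $r(f)\ge2$, then Proposition 7.1 gives $x_f(h_{\mathfrak q})=0$ for every $\mathfrak q$. These $f$ form a thin set by Lemma 4.2, and Lemma 4.1 gives the bound. The levels $N$ and $Np$ affect only the constant. ∎

*Proof of Corollary 4.* The dimension of $J_0(Np^n)$ is $\asymp p^n$, and each newform occurs in it with multiplicity $O(n)$. Theorem 3(2), applied to the divisors of $N$, shows that $O(p^{n/2})$ of these newforms have $r(f)\ge2$.

Each exceptional form has $r(f)=O(n)$, by the standard bound in terms of the conductor. Also $\operatorname{rank}A_f(\mathbb Q)/\dim A_f$ is at most $\dim H^1(\mathbb Z[1/Np],\bar\rho_f^{\rm ss})$. This is bounded, since $R$ is semilocal and so only finitely many $\bar\rho_f^{\rm ss}$ occur. Hence the exceptional forms contribute $o(p^n)$ to both ranks.

Every other newform contributes $(1-\varepsilon(f))/2$ times its multiplicity to both ranks [GZ, KL]. Finally, the root numbers of the newforms of level $N'$ sum to $O(N'^{1/2+\epsilon})$, by the class number formula for the fixed points of the Fricke involution and Möbius inversion. ∎

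## 8. Hida families

Return to the notation of §1. We use three known results.

- **Hida's horizontal theorem** [Hi1, Hi2]. If $\mathbf f$ does not have CM, then the degree of the Hecke field of $f_P$ over $\mathbb Q(\mu_{p^\infty})$ is unbounded on every infinite set of arithmetic points of fixed weight.
- **Rohrlich's theorem** [Ro], as extended by Jia [Ji]. Fix a self-dual Hecke character of infinity type $(1,0)$ of an imaginary quadratic field. Among its finite order anticyclotomic twists unramified outside a fixed finite set, all but finitely many have central order of vanishing at most one.
- **Galois invariance** [GZ, Corollary V.1.3]. In weight two, the condition $r(g)\ge2$ is preserved by Galois conjugation of $g$.

**Proposition 8.1.** *Let $\eta$ be a trivial or quadratic Dirichlet character of conductor $D$ prime to $p$. Then $r(f_P^\dagger\otimes\eta)\le1$ for all but finitely many $P$ of weight two.*

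*Proof.* Let $g_P$ be the newform attached to $f_P^\dagger\otimes\eta$.

If $\mathbf f$ has CM, then the $g_P$ come from self-dual Hecke characters of infinity type $(1,0)$. Their ratios are finite order anticyclotomic characters unramified outside $NDp$. So Rohrlich's theorem applies.

Now suppose that $\mathbf f$ does not have CM, and that $r(g_P)\ge2$ for infinitely many $P$ of weight two. Let $p^m$ be the conductor of $\theta_P$. Each $m$ occurs for only finitely many $P$, so we may assume $m\ge2$.

The local component of $g_P$ at $p$ is a principal series whose characters restrict to $\theta_P^{\pm1}$ on $\mathbb Z_p^\times$. So $g_P$ has level $N'p^{2m}$ with $N'\mid ND^2$.

All Galois conjugates of $g_P$ have this level and have analytic rank at least two. Theorem 3(2) therefore gives
$$[\mathbb Q(g_P):\mathbb Q]\le Cp^m,$$
with $C$ independent of $P$.

An automorphism fixing $g_P$ fixes its local component at $p$, so it sends $\theta_P$ to $\theta_P^{\pm1}$. Hence $\mathbb Q(g_P,\theta_P)$ has degree at most $2Cp^m$. This field contains $\mu_{p^{m-1}}$. It also contains the Hecke field of $f_P$, which is the newform attached to $g_P\otimes\eta\theta_P$. Therefore
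$$[\mathbb Q(\mu_{p^\infty})(f_P):\mathbb Q(\mu_{p^\infty})]\le\frac{2Cp^m}{(p-1)p^{m-2}}=\frac{2Cp^2}{p-1}$$
for infinitely many $P$ of weight two. This contradicts Hida's theorem. ∎

*Proof of Theorem 1.* Part (1) is Proposition 8.1 with $\eta=1$.

For (2), restrict the two-variable $p$-adic $L$-function [Ki, GS] to the central line defined by $\Theta$, and clear denominators. This gives $\mathcal L\in\mathbb I$ such that, for all but finitely many $P$ of even weight, $\mathcal L(P)\ne0$ if and only if $L(f_P^\dagger,k_P/2)\neq0$. (Compare [Ho2, Theorem 7].) By (1), $\mathcal L\neq0$. So it vanishes at only finitely many $P$.

For (3), apply Proposition 8.1 with $\eta=1$ and $\eta=\chi_F$. For all but finitely many $P$ of weight two, both factors of
$$L(f_P^\dagger/F,s)=L(f_P^\dagger,s)\,L(f_P^\dagger\otimes\chi_F,s)$$
vanish to order at most one at $s=1$. The product has sign $\chi_F(-Np^{2m})=-1$, so it has a simple zero.

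By Howard's extension of the Gross–Zagier formula [Ho2, Proposition 3], for all but finitely many $P$ of weight two a simple zero implies that $\mathfrak z_F$ has non-zero specialization at $P$. A torsion class has non-zero specialization at only finitely many $P$. Hence $\mathfrak z_F$ is not torsion. ∎
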